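\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Fl}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sym}{Sym}

\title{White's conjecture for powers of representable polymatroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent White's conjecture, extended to discrete polymatroids by Herzog and Hibi, says that the toric ideal of a polymatroid is generated by symmetric exchange relations. Larson recently disproved it with a binary matroid. We show that it holds for the $k$-th power of every polymatroid that is representable over some field, as soon as $k\ge2$. It also holds for all products of such powers and polymatroids with the strong exchange property, which extends a theorem of Nicklasson.
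\end{abstract}

\maketitle

\section{Polymatroidal bases}
Fix a field $\K$, and write $\deg_if$ for the exponent of $x_i$ in a monomial $f\in\K[x_1,\dots,x_n]$.

\begin{defi}
A nonempty set $B$ of monomials of equal degree is a \emph{polymatroidal basis} if, whenever $f,g\in B$ and $\deg_if>\deg_ig$, some $j$ satisfies $\deg_jf<\deg_jg$ and $\frac{x_j}{x_i}f\in B$. It has the \emph{strong exchange property} (SEP) if every $j$ with $\deg_jf<\deg_jg$ will do.
\end{defi}

One can always choose $j$ so that $\frac{x_i}{x_j}g\in B$ as well \cite{HH}. The \emph{toric ideal} $\J_B$ is the kernel of the map $\K[y_f: f\in B]\to\K[B]$, $y_f\mapsto f$. For such $f,g,i,j$, the binomial $y_fy_g-y_{x_jf/x_i}\,y_{x_ig/x_j}\in\J_B$ is a \emph{symmetric exchange relation}.

\begin{conj}[White \cite{W}, Herzog--Hibi \cite{HH}]\label{conj}
The symmetric exchange relations generate $\J_B$.
\end{conj}

The conjecture was proved for bases with the SEP in \cite{HH}, and for their products by Nicklasson \cite{N}. Among matroids, it holds in the graphic \cite{Bl}, rank three \cite{Ka}, strongly base orderable \cite{LM} and paving \cite{Bo,YY} cases. Laso\'n and Micha{\l}ek \cite{LM} proved it up to saturation.

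Larson \cite{La} then found a binary matroid of rank nine for which it fails. Since then Ercan \cite{E} has proved the conjecture for several more classes, including regular and split matroids and matroids of rank at most five. He also proved it for the powers of these, and for the proper powers of Larson's example. We will see that this last result is an instance of a theorem on all representable polymatroids.

\begin{defi}
We call $B$ \emph{representable} if there are subspaces $V_1,\dots,V_n$ spanning a finite-dimensional space $V$, over any field $\F$, such that
\[
B=\Big\{x^\alpha \ \Big|\ |\alpha|=\dim V,\ \ \sum_{i\in S}\alpha_i\le\dim\sum_{i\in S}V_i\ \text{ for all }S\Big\}.
\]
\end{defi}

The field $\F$ is unrelated to $\K$, and we take it algebraically closed.

\begin{ex}
If all $\dim V_i\le1$, we get the matroids representable over $\F$, Larson's example among them. If the $V_i$ are coordinate subspaces, we get the transversal polymatroids.
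\end{ex}

An \emph{exchange} in an ordered sequence of monomials from $B$ replaces two entries $f,g$ by $\frac{x_j}{x_i}f,\frac{x_i}{x_j}g\in B$, with no condition on the exponents. We finish this section by recalling that this freedom costs nothing.

\begin{lem}[{\cite[Lemma 1.5]{N}}]\label{lem:nonproper}
The binomial given by any exchange lies in the ideal generated by the symmetric exchange relations.
\end{lem}

\section{Powers of representable bases}
The product $B_1B_2=\{f_1f_2 \mid f_i\in B_i\}$ of polymatroidal bases is polymatroidal. A \emph{proper power} of $C$ is a basis $C^k$ with $k\ge2$. Our main result is the following, where $\circ$ is the Segre product.

\begin{thm}\label{thm:main}
Let $B=B_1\cdots B_s$, where each $B_j$ is a proper power of a representable polymatroidal basis or has the SEP. Then
\begin{enumerate}
\item any two sequences in $B$ with the same length and the same product are connected by exchanges, so $\J_B$ is generated by symmetric exchange relations, and
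\item $\K[B]\cong\K[B_1]\circ\dots\circ\K[B_s]/L$, where $L$ is generated by binomials of degree one.
\end{enumerate}
\end{thm}

In particular Conjecture \ref{conj} holds for $C^2,C^3,\dots$ whenever $C$ is representable. By Larson's example, the bound $k\ge2$ is optimal. When all the factors have the SEP we recover \cite[Theorem 2.5]{N}, whose second part extends Conca's theorem on transversal polymatroids \cite{C}.

Squaring helps because the whole failure of the conjecture can be moved into one prescribed pair of factors.

\begin{thm}\label{thm:pair}
Let $C$ be representable, let $d\ge2$, and fix two of the positions $1,\dots,d$. Any two sequences of $d$ monomials from $C$ with the same product are connected by
\begin{itemize}
\item exchanges, and
\item replacements of the entries in the two fixed positions by entries of $C$ with the same product.
\end{itemize}
In particular $\J_C$ is generated by quadrics.
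\end{thm}

The essential case is $d=3$. We say \emph{base} for a basis of a matroid.

\begin{thm}\label{thm:three}
Let $M$ be a representable matroid whose ground set $E$ is a disjoint union of three bases. Let $\R$ be the set of bases that occur in such partitions. Call $P,P'\in\R$ \emph{adjacent} if they differ in one element and there are partitions $(P,Q,K)$ and $(P',Q',K)$ with the same third base. Then the graph $\R$ is connected.
\end{thm}

For partitions into two bases the analogous graph can be disconnected \cite{La}.

To prove Theorem \ref{thm:three}, we attach logarithmic differential forms to a connected component of $\R$. We show that these forms vanish by restricting them to lines. Section \ref{sec:forms} contains the vanishing theorem, and Section \ref{sec:three} applies it. Theorems \ref{thm:pair} and \ref{thm:main} are deduced in Section \ref{sec:main}. Our arguments need a representation, and we do not settle the case of general polymatroids.

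\section{Matroid unions and logarithmic forms}\label{sec:forms}
Let $M$ be given by vectors $v_e\in V$ over $\F$, with rank function $r$. Products of vectors in $\F^A$ are taken coordinatewise, and $z|_Y$ is $z$ with its coordinates outside $Y$ set to zero. Put
\[
Z(A)=\Big\{z\in\F^A \ \Big|\ \sum z_ev_e=0\Big\}.
\]

We use the matroid union theorem \cite[Chapter 42]{S}: a set $A$ splits into independent sets of $M_1,\dots,M_w$ if and only if $|X|\le\sum r_{M_i}(X)$ for all $X\subseteq A$. Let $wM$ be the union of $w$ copies of $M$. A set $A$ is \emph{cyclic} if it is a union of circuits of $wM$. Equivalently, the function $\nu(X)=|X|-w\,r(X)$ is smaller on every proper subset of $A$ than on $A$.

For cyclic $A$, the dual $N_A$ of $wM|A$ is loopless of rank $p=\nu(A)$. Its bases are the sets $J$ for which $A\setminus J$ is a disjoint union of $w$ bases of $M|A$. Its flats are the sets $F$ with $A\setminus F$ cyclic, and $N_A/F=N_{A\setminus F}$.

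The flats of rank one will be called \emph{classes}, and $\Y$ is the set of classes. For a class $Y$, let $M_Y=(M|A)/(A\setminus Y)$, and let $\rho_Y$ be its rank. Since $\nu(A\setminus Y)=p-1$,
\begin{equation}\label{eq:class}
|Y|=w\rho_Y+1 .
\end{equation}
Every base of $M|A$ meets $Y$ in a spanning set of $M_Y$.

\emph{Until Section \ref{sec:main} we take $w=2$.} Fix a cyclic set $A$, and put $Z=Z(A)$ and $U=Z^*$. Let $U_F\subseteq U$ be spanned by the coordinates $z_e$ with $e\in F$, so that $U/U_F=Z(A\setminus F)^*$. Let $Z_Y=\{z|_Y \mid z\in Z\}$, which is the space of linear relations of $M_Y$. Finally put $V'=(\bigoplus_Y Z_Y)/Z$. The linear forms on $V'$ are the relations among the spaces $U_Y$, that is, the kernel of $\bigoplus U_Y\to U$.

\begin{lem}\label{lem:classes}
Choose a generic $u_Y\in Z_Y$ for each class, with image $v'_Y\in V'$. For every base $J$ of $N_A$, the classes that miss $J$ split into two sets, each of which indexes a basis of $V'$. Moreover:
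\begin{enumerate}
\item $\Y$ splits into two families, in each of which the sum of the $U_Y$ is direct;
\item for $\emptyset\ne\mathcal S\subseteq\Y$, the relations among the $U_Y$ with $Y\in\mathcal S$ form a space of dimension less than $|\mathcal S|/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Split $A\setminus J$ into bases $P_1,P_2$ of $M|A$, and let $\Y_i$ be the set of classes with $|P_i\cap Y|=\rho_Y+1$. By \eqref{eq:class}, the sets $\Y_1$ and $\Y_2$ partition the classes that miss $J$. Also $|\Y_i|=r(A)-\sum_Y\rho_Y=\dim V'$.

For $Y\in\Y_i$ pick $u_Y\ne0$ supported in $P_i$. The corresponding $v'_Y$ are independent, because no nonzero element of $Z$ is supported in $P_i$. They remain independent for generic $u_Y$.

A linear form on $V'$ that vanishes on a basis is zero. So $\Y_1$ and $\Y\setminus\Y_1$ are families as in (1). For (2), let $m$ be the dimension in question, and choose $J$ to meet a class in $\mathcal S$. Each $\Y_i$ has at least $m$ members in $\mathcal S$, so $|\mathcal S|\ge2m+1$.
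\end{proof}

Call a pair $a,b\in\F^A$ \emph{spanning} if the vectors $v_e\otimes(a_e,b_e)$ span a space of dimension $2r(A)$. Let
\[
\Lambda(a,b)=\{\lambda\in\F^A \mid \lambda a,\lambda b\in Z\}
\]
be the space of relations among these vectors. By Laplace expansion, for generic $a,b$ they represent $2M|A$, so the coordinate functions on $\Lambda(a,b)$ represent $N_A$.

As $N_A$ is loopless, some $\lambda\in\Lambda(a,b)$ has no zero coordinate. Replacing $(a,b)$ by $(\lambda a,\lambda b)$ shows that a generic pair in $Z^2$ also represents $N_A$. For such a pair $\one\in\Lambda(a,b)$, so all elements of $\Lambda(a,b)$ are constant on the classes. We want to show that these constants are generic. The first step concerns the fibres of coordinatewise multiplication. For graphs, the components of these fibres were determined in \cite{LMSW}.

\begin{lem}\label{lem:hadamard}
Suppose that $p\ge2$ and that all classes are singletons. Then there are $a,b\in Z$ and $s\in\Lambda(a,b)$ such that both $(a,b)$ and $(\one,s)$ are spanning.
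\end{lem}
\begin{proof}
Let $m=|A|$ and $L=Z^\perp$, so that $\dim Z^2=m+p$. A pair fails to be spanning exactly when $\ell a+\ell'b=0$ for some nonzero $(\ell,\ell')\in L^2$.

Let $L_X=L\cap\F^X$. Every base of $M|A$ has at least $\dim L_X$ elements in $X$, and any two elements of $A$ are avoided by two disjoint bases. Hence $|X|\ge2\dim L_X+2$ whenever $L_X\ne0$.

Let $\mathcal G\subseteq Z^2$ be the open set of spanning pairs with $(a_e,b_e)\neq(0,0)$ for all $e$. We claim that its complement has codimension at least two. If not, there is an irreducible set of dimension $m+p-1$ of pairs with all $(a_e,b_e)\ne(0,0)$, on which the solutions $(\ell,\ell')$ form a space of constant dimension $\kappa\ge1$. Map this set to $(\mathbb P^1)^A$. The fibres have dimension at most $\dim\Lambda(a,b)=p+\kappa$. So the image, together with the nonzero solutions, gives a variety of dimension at least $m-1$. But a solution with support $X$ determines the points $(a_e:b_e)$ for $e\in X$. Hence that variety has dimension at most
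\[
\max_{X:\,L_X\neq 0}\,(2\dim L_X+m-|X|)\le m-2 .
\]
This proves the claim.

The map $\mu:Z^2\to\F^A$, $\mu(a,b)=ab$, is smooth on $\mathcal G$. Indeed, if $\tau$ annihilates the image of its differential, then $(\tau b,-\tau a)$ is a solution as above.

We show that $\F(\mu)$ is algebraically closed in $\F(Z^2)$. As $\F[Z^2]$ is normal and graded, it suffices to treat a homogeneous polynomial $\phi$ that is algebraic over $\F(\mu)$. At $x\in\mathcal G$ the functions $\mu_e-\mu_e(x)$ are part of a system of local coordinates. A power series ring is algebraically closed in a power series ring with more variables, so
\[
\phi=\sum_\alpha\phi_\alpha(x)\,(\mu-\mu(x))^\alpha .
\]
The coefficients $\phi_\alpha$ are Hasse derivatives of $\phi$ in \'etale coordinates. They are therefore regular on $\mathcal G$, and by the claim they are polynomials. Since $\phi_\alpha$ is homogeneous of degree $\deg\phi-2|\alpha|$, the sum is finite. Thus $\phi\in\F[\mu]$.

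So the generic fibre of $\mu$ is geometrically irreducible. The variety
\[
\{(a,b',a',b)\in\mathcal G\times\mathcal G \mid ab'=a'b\}
\]
is smooth over $\F^A$, and hence irreducible. Where no coordinate vanishes, put $s=a'/a=b'/b$, so that $s\in\Lambda(a,b)$. Take a generic $(z,z')\in Z^2$. At the point $(z,z',z,z')$ the pair $(a,b)$ is spanning. At $(z,z',z',z)$ the pair $(\one,s)$ is spanning. Both conditions are open, so both hold at a generic point.
\end{proof}

Let $\X$ be the variety of triples $(a,b,s)$ with $(a,b)\in Z^2$ spanning and $s\in\Lambda(a,b)$. It is a vector bundle over an open subset of $Z^2$. So it is irreducible, and $s$ is constant on the classes at all of its points.

\begin{lem}\label{lem:dominant}
If $p\ge2$, the map $\X\to\F^\Y$, $(a,b,s)\mapsto(s_Y)$, is dominant.
\end{lem}
\begin{proof}
For $s\in\F^\Y$, the space $Z_s=\{z\in Z\mid sz\in Z\}$ is the kernel of the map
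\[
\bigoplus Z_Y\to V'\oplus V',\qquad (z_Y)\mapsto\Big(\sum\bar z_Y,\ \sum s_Y\bar z_Y\Big).
\]
Over the open set of $s$ where this map is onto, the triples $(a,b,s)$ with $a,b\in Z_s$ form a vector bundle. It suffices to show that $(a,b)$ is spanning at its generic point. Consider the following open conditions.
\begin{enumerate}
\item The vectors $(\overline{a|_Y},\overline{b|_Y})$, $Y\in\Y$, span $V'\oplus V'$.
\item For each class $Y$, the pair $(a|_Y,b|_Y)$ is spanning for $M_Y$.
\end{enumerate}
By Lemma \ref{lem:classes}, $|\Y|=2\dim V'+p$, and any two of the vectors $v'_Y$ are avoided by two disjoint bases. So Lemma \ref{lem:hadamard} applies to these vectors. Identify their space of relations with $Z\cap\bigoplus\F u_Y$. The lemma then gives a point of the bundle that satisfies (1).

Two disjoint bases avoid $v'_Y$, so $Z_s\to Z_Y$ is onto for generic $s$. A generic pair in $Z_Y^2$ is spanning for $M_Y$, being the restriction of a spanning pair. Hence (2) holds generically.

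By (2) and \eqref{eq:class}, every element of $\Lambda(a,b)$ is constant on the classes. Then (1) gives $\dim\Lambda(a,b)=p$, which says that $(a,b)$ is spanning.
\end{proof}

Next we recall the logarithmic forms of Orlik and Solomon \cite{OT}. Let $c$ be an alternating function on the ordered bases of $N_A$, with values in a vector space. For a flag $\Fl$ of flats $\emptyset=F_0\subset\dots\subset F_p=A$, put
\[
c[\Fl]=\sum_{e_i\in F_i\setminus F_{i-1}}c(e_1,\dots,e_p).
\]
We call $c$ \emph{null} if $c[\Fl]=0$ for all $\Fl$. If $\Lambda$ represents $N_A$, let
\[
\omega_c=\sum_Jc(J)\bigwedge_{e\in J}\frac{d\lambda_e}{\lambda_e},
\]
a top form on $\Lambda$. It has at most a simple pole along the hyperplane of each class $Y$. Its residue there is the form of the function $\sum_{e\in Y}c(e,\,\cdot\,)$ on $N_A/Y$. For $p\ge1$ the coefficient of $\omega_c$ is homogeneous of degree $-p$, so it is zero if it has no poles. By induction on $p$, \emph{the form $\omega_c$ vanishes if and only if $c$ is null.}

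\begin{lem}\label{lem:line}
Let $p\ge2$. Let $c$ take values in a finite-dimensional space $T$ with subspaces $T_Y$, and suppose that $c[\Fl]\in T_{F_1}$ for all $\Fl$. Split $\Y$ into two families. Suppose that for $i=1,2$ there is a basis of $T$ such that every $T_Y$ in family $i$ is spanned by a subset of it. Let $T^{i,j}$ be spanned by the vectors of this basis that lie in at least $j$ of the $T_Y$ in family $i$.

If $T^{i,j}=0$ for $j>p/2$, and $T^{1,p/2}\cap T^{2,p/2}=0$ when $p$ is even, then $c$ is null.
\end{lem}
\begin{proof}
Take a generic $(a,b,s)\in\X$. Let $f(\sigma)$ be the coefficient of $\omega_c$ at the point $\sigma\one-s$ of $\Lambda(a,b)$. Then
\begin{equation}\label{eq:poles}
f(\sigma)=\sum_Y\frac{f_Y}{\sigma-s_Y}\quad\text{with } f_Y\in T_Y,\qquad\text{and}\qquad f(\sigma)=O(\sigma^{-p})\ \text{ at }\infty .
\end{equation}
By Lemma \ref{lem:dominant}, it suffices to show that \eqref{eq:poles} forces $f=0$ for generic $(s_Y)$.

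The part of $f$ that comes from family $i$ has the form $\sum_t t\,g_t(\sigma)/\pi_t(\sigma)$. Here $t$ runs over the $i$-th basis, $\pi_t$ is the product of the $\sigma-s_Y$ over the $Y$ in the family with $t\in T_Y$, and $\deg g_t<\deg\pi_t$. The condition at $\infty$ is a linear system in the coefficients of the $g_t$, and its entries are polynomials in the $s_Y$. So it suffices to show that the system has only the zero solution when $s_Y=0$ in the first family and $s_Y=1$ in the second.

A nonzero solution there gives $f\ne0$ with poles of orders $j_1,j_2\le p/2$ at $0$ and $1$, and no others. Its leading coefficients at these points lie in $T^{1,j_1}$ and $T^{2,j_2}$. The condition at $\infty$ gives $j_1+j_2\ge p$. Hence $j_1=j_2=p/2$ and $f=t\,\sigma^{-p/2}(\sigma-1)^{-p/2}$ with $t$ constant. Then $t\in T^{1,p/2}\cap T^{2,p/2}=0$, a contradiction.
\end{proof}

We can now prove the vanishing theorem. Write $(U_F)$ for the ideal of $\Sym U$ generated by $U_F$.

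\begin{prop}\label{prop:vanish}
Let $p\ge2$, and let $c$ take values in $\Sym^pU$. Suppose that $c[\Fl]\in(U_{F_i})^{i+1}$ for all flags $\Fl$ and all $1\le i\le p-1$. Then $c$ is null, unless $p=2=\operatorname{char}\F$. In that case each $c[\Fl]$ is the square of an element of $U_{F_1}$.
\end{prop}
\begin{proof}
We first show that the differential $dc$ is null. It takes values in $T=U\otimes\Sym^{p-1}U$. Let $T_Y$ be spanned by the tensors of total degree at least two in $U_Y$. Take the two families from Lemma \ref{lem:classes}(1). For each family, choose a basis of $U$ containing bases of all its $U_Y$, and use the resulting monomial basis of $T$. Clearly $T^{i,j}=0$ for $j>p/2$.

Suppose $t=\sum_\theta u_\theta\otimes\theta\in T^{i,p/2}$, where $\theta$ runs over monomials. Each $\theta$ that occurs has odd degree in exactly one $U_Y$ of the family, and then $u_\theta\in U_Y$. The span $U'$ of the $u_\theta$ depends only on $t$. So if $t\in T^{1,p/2}\cap T^{2,p/2}$, then for each family, $U'$ has a basis of vectors taken from the $U_Y$ of that family. Comparing the two bases gives $\dim U'$ independent relations among at most $2\dim U'$ of the $U_Y$. By Lemma \ref{lem:classes}(2) we get $t=0$. Now Lemma \ref{lem:line} shows that $dc$ is null.

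This finishes the proof in characteristic zero. In characteristic $q>0$ it shows that every $c[\Fl]$ is a $q$-th power, which settles the case $p=2$.

Let $p\ge3$. A $q$-th power of degree $p$ in $(U_{F_{p-2}})^{p-1}$ lies in $\Sym^pU_{F_{p-2}}$. Suppose $c$ is not null, and let $i$ be minimal such that $c[\Fl]\in\Sym^pU_{F_i}$ for all $\Fl$. Then $1\le i\le p-2$. Choose a flag with $c[\Fl]\notin\Sym^pU_F$, where $F=F_{i-1}$, and take the iterated residue of $c$ along $F_1,\dots,F_{i-1}$.

Identify $\bar U=U/U_F$ with a complement of $U_F$, and expand this residue in the monomials of a basis of $U_F$. Some coefficient $c'$ is not null and takes values in $\Sym^k\bar U$ with $k\ge1$. It is a function on the bases of $N_{A\setminus F}$, which has rank at least three. Its value on a flag starting with the class $Y$ lies in $\Sym^k\bar U_Y$.

Apply Lemma \ref{lem:line} to $A\setminus F$, with $T_Y=\Sym^k\bar U_Y$ and monomial bases as before. Here $T^{1,2}=T^{2,2}=0$, so $c'$ is null. This is a contradiction.
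\end{proof}

\section{Proof of Theorem \ref{thm:three}}\label{sec:three}
Suppose $|X|=3r(X)$ for some $\emptyset\ne X\ne E$. Then the partitions of $E$ are obtained by combining partitions for $M|X$ and for $M/X$, and we finish by induction on $|E|$. So we assume that
\begin{equation}\label{eq:stable}
|X|<3r(X)\quad\text{for }\emptyset\ne X\ne E .
\end{equation}
Let $r=\dim V\ge1$ be the rank of $M$. The set $E$ is cyclic, because $\nu(X)\le|X|/3<r=\nu(E)$ for $X\ne E$. The elements of $\R$ are the common bases of $M$ and $N=N_E$.

Let $h:\R\to\{0,1\}\subset\F$ be the indicator function of a connected component. We must show that $h$ is constant. Let $\eta$ be the alternating $r$-form on $\F^E$ whose value on an ordered set $P$ of unit vectors is
\[
\eta(P)=h(P)\det(v_P)\ \text{ if }P\in\R,\qquad \eta(P)=0\ \text{ otherwise.}
\]
Let $I$ be an ordered independent set of $N$ of size $r-p$, with $p\ge1$. Let $A$ be the complement of its closure in $N$. Then $A$ is cyclic and $\nu(A)=p$. We use the notation of Section \ref{sec:forms} for $A$.

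\begin{lem}\label{lem:local}
Let $p\le2$. Let $A=D\sqcup K$, where $K$ is a base of $M|A$ and $D$ spans $M|A$. Then $\eta(I,\,\cdot\,)$ vanishes on $\bigwedge^pZ(D)$.
\end{lem}
\begin{proof}
Extend $I$ to a base of $N$, and split the complement into two bases of $M$. Each of them meets $A$ in a base of $M|A$. Let $Q'$ and $Q''$ be their parts outside $A$.

Call a $p$-set $J\subseteq D$ \emph{relevant} if $I\cup J$ is a base of $M$ and $D\setminus J$ is a base of $M|A$. A relevant set gives the partition
\[
(I\cup J,\ (D\setminus J)\cup Q',\ K\cup Q'').
\]
So relevant sets that differ in one element give the same value of $h$. Only relevant sets contribute to the value of $\eta(I,\,\cdot\,)$ on $\bigwedge^pZ(D)$. If $h$ is constant on them, this value is a multiple of $\det(v_I,0,\dots,0)=0$. This covers the case $p=1$.

Let $p=2$, and let $z,z'$ be a basis of $Z(D)$. The relevant sets are the edges of a graph on $D$, with symmetric weights
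\[
w_{ef}=\det(v_I,v_e,v_f)\,(z_ez'_f-z_fz'_e).
\]
We have $\sum_fw_{ef}=0$ for every $e$. The function $h$ is constant on the edges of each component, and we may assume that at least two components have edges. It suffices to show that each component $\Gamma$ has total weight zero.

Choose a vertex $f$ on an edge outside $\Gamma$. Every vertex of $\Gamma$ is parallel to $f$ in $M/I$ or in $(M|D)^*$. Two vertices that are parallel to $f$ in the same matroid are not joined. So $\Gamma$ is bipartite. Summing the equations $\sum_gw_{eg}=0$ over the vertices $e$ on one side gives the claim.
\end{proof}

Define a function on the ordered bases of $N_A$ by
\[
c_I(e_1,\dots,e_p)=\eta(I,e_1,\dots,e_p)\,z_{e_1}\cdots z_{e_p}\in\Sym^pU .
\]
With $Y_i=F_i\setminus F_{i-1}$, we have $c_I[\Fl](z)=\eta(I,z|_{Y_1},\dots,z|_{Y_p})$.

\begin{lem}\label{lem:null}
Every $c_I$ is null.
\end{lem}
\begin{proof}
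We use induction on $p$. For $p=1$ we must show that $\eta(I,\,\cdot\,)$ vanishes on $Z$. If it does not, the vectors $(v_e,\eta(I,e))$, $e\in A$, define a matroid $M^+$ of rank $r(A)+1$. We have $|A|=2r(A)+1$, and $|X|\le2r(X)$ for $X\subsetneq A$. So the union theorem splits $A$ into a base $D$ of $M^+$ and a base $K$ of $M|A$. Then $\eta(I,\,\cdot\,)$ does not vanish on $Z(D)$, contrary to Lemma \ref{lem:local}.

Let $p\ge2$ and $1\le i\le p-1$. Expanding the first $i$ arguments gives
\[
c_I[\Fl]=\sum_{e_1\in Y_1,\dots,e_i\in Y_i} z_{e_1}\cdots z_{e_i}\ \eta(I,e_1,\dots,e_i,z|_{Y_{i+1}},\dots,z|_{Y_p}).
\]
By induction, the last factor vanishes on $Z(A\setminus F_i)$. So $c_I[\Fl]\in(U_{F_i})^{i+1}$, and Proposition \ref{prop:vanish} applies.

There remains the case $p=2=\operatorname{char}\F$, where
\[
\eta(I,z|_Y,z|_{A\setminus Y})=\phi_Y(z)^2\quad\text{with }\phi_Y\in U_Y .
\]
Let $(a,b,s)\in\X$ be generic, so that $\one,s$ is a basis of $\Lambda(a,b)$. Its Pl\"ucker coordinates $s_e+s_f$ are proportional to the complementary minors of the matrix with columns $v_g\otimes(a_g,b_g)$, $g\in A$. We take determinants in the span of $A$. Laplace expansion shows that $\eta(I,a,sa)$ is a multiple of
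\[
\sum_K a^{A\setminus K}\,b^K\det(v_K)\sum_{\{e,f\}\subseteq A\setminus K}\eta(I,e,f)\det(v_{A\setminus(K\cup\{e,f\})}),
\]
where $K$ runs over the bases of $M|A$. If $A\setminus K$ spans, the determinants in the inner sum are the Pl\"ucker coordinates of $Z(A\setminus K)$. Otherwise they are zero. So each inner sum vanishes by Lemma \ref{lem:local}, and
\[
\sum_Ys_Y\,\phi_Y(a)^2=\eta(I,a,sa)=0\quad\text{on }\X .
\]
By Lemma \ref{lem:dominant} we may treat the $s_Y$ as independent variables. The identity then holds for all $a\in Z_s$ with coordinates in $\F(s)$. The $s_Y$ are linearly independent over the subfield of squares of $\F(s)$, so each $\phi_Y$ vanishes on $Z_s$. Hence $\phi_Y(a)=0$ on $\X$. Since $\X$ dominates $Z^2$, we get $\phi_Y=0$.
\end{proof}

Now we are ready to finish the proof. Let $\Lambda\subseteq\F^E$ represent $N$, with Pl\"ucker coordinates $\beta_P$, and put
\[
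\Delta(t)=\sum_{P\in\R}\det(v_P)\beta_P\,t^P,\qquad \Delta_h(t)=\sum_{P\in\R}h(P)\det(v_P)\beta_P\,t^P .
\]
By the Cauchy--Binet formula, $\Delta(t)$ is the determinant of the map $\Lambda\to V$ given by $\lambda\mapsto\sum t_e\lambda_ev_e$. So if $\Delta(t)=0$, there is a nonzero $\lambda\in\Lambda$ with $z=t\lambda\in Z(E)$.

The support $A$ of $\lambda$ is cyclic, and $\dim(\Lambda\cap\F^A)=\nu(A)$. If $A\ne E$, then $t|_A=z/\lambda$ varies in a set of dimension at most
\[
\dim Z(A)+\nu(A)-1=2|A|-3r(A)-1\le|A|-2,
\]
by \eqref{eq:stable}. Hence $A=E$ on a dense subset of the hypersurface $\Delta=0$. There
\[
\Delta_h(t)=\sum_P\eta(P)\,z^P\beta_P/\lambda^P .
\]
This is the coefficient of $\omega_{c_\emptyset}$ at $\lambda$, evaluated at $z$, and it is zero by Lemma \ref{lem:null}.

Being multilinear, $\Delta$ has no repeated factor, so it divides $\Delta_h$. Comparing degrees shows that $\Delta_h$ is a scalar multiple of $\Delta$. Every $P\in\R$ has a nonzero coefficient in $\Delta$, so $h$ is constant. \qed

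\section{Proofs of Theorems \ref{thm:pair} and \ref{thm:main}}\label{sec:main}
Call two bases $S,S'$ of a matroid \emph{matched} if the pairs $(e,e')\in(S\setminus S')\times(S'\setminus S)$ for which $S-e+e'$ is a base form a perfect matching. Their complements are then matched in the dual matroid.

\begin{lem}\label{lem:cycle}
Let $h$ be a nonconstant function on the common bases of matroids $N_1$ and $N_2$. Choose common bases $S,S'$ with $h(S)\ne h(S')$ and $|S\setminus S'|$ minimal. Then $S$ and $S'$ are matched in both $N_1$ and $N_2$.
\end{lem}
\begin{proof}
For $e\in S\setminus S'$ and $e'\in S'\setminus S$, draw an arc $e\to e'$ if $S-e+e'$ is a base of $N_1$. Draw an arc $e'\to e$ if it is a base of $N_2$. Every vertex has an outgoing arc, so there is a shortest directed cycle $\Gamma$, and it has no chords.

If the single exchanges between $X\subseteq S$ and $X'$ contain a unique perfect matching, then $(S\setminus X)\cup X'$ is a base \cite[Theorem 39.13]{S}. Thus $S\triangle\Gamma$ is a common base. It equals $S'$, since otherwise it would be closer to both $S$ and $S'$. So the whole digraph is the cycle $\Gamma$.
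\end{proof}

Consider the following statement, of the kind used in \cite{Bl}.
\begin{itemize}
\item[$(\ast_d)$] Let the ground set of a matroid representable over $\F$ be a disjoint union of $d$ bases. A function on the bases occurring in such partitions is constant if it is constant on the parts of each partition.
\end{itemize}
Theorem \ref{thm:three} gives $(\ast_3)$.

\begin{lem}\label{lem:link}
Let $w\ge2$, and assume $(\ast_d)$ for $3\le d\le w$. Let $M$ be representable over $\F$. Let $S,S'$ be disjoint unions of $w$ bases of $M$, matched in $wM$. Then they have partitions into bases that agree except in two parts.
\end{lem}
\begin{proof}
First let $S=S_0+e$ and $S'=S_0+e'$. By induction on $w$, it suffices to find one common part when $w\ge3$. Add an element $g$ whose vector is generic in the span of $v_e$ and $v_{e'}$. For $I\subseteq S_0$, the set $I+g$ is a base if and only if $I+e$ or $I+e'$ is.

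So each partition of $S_0+g$ remains a partition into bases when $g$ is replaced by at least one of $e,e'$, and each of the two cases occurs. By $(\ast_w)$, some base $K$ is a part of a partition of each kind. If $g\notin K$, it is the required common part. If $g\in K$, then both $K-g+e$ and $K-g+e'$ are bases, and any other part of either partition will do.

In general, let $A$ be the largest cyclic subset of $S\cup S'$ for $wM$. Then $S\setminus S'$ and $S'\setminus S$ are bases of $N_A$. As $S$ and $S'$ are matched, these two bases meet the same classes $Y_1,\dots,Y_p$.

In any partition of $S$ or $S'$, each part meets $A$ in a base of $M|A$. By \eqref{eq:class}, it meets each $Y_i$ in a base of $M_{Y_i}$. These intersections with the $Y_i$ can be replaced by any other bases of the $M_{Y_i}$. Indeed, reducing modulo the span of $A\setminus Y_i$ shows that no linear relation within $A$ can involve the new elements of $Y_i$.

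Now apply the first case to $S\cap Y_i$ and $S'\cap Y_i$ in $M_{Y_i}$, putting the two exceptional parts first. Outside the $Y_i$, use a fixed partition of $S$ for both sets.
\end{proof}

For $d\ge4$, statement $(\ast_d)$ now follows by induction. If the function were not constant, apply Lemma \ref{lem:cycle} to $M$ and $((d-1)M)^*$. It gives two bases with different values whose complements are matched in $(d-1)M$. By Lemma \ref{lem:link}, these complements have partitions with a common part, which is a contradiction. So Lemma \ref{lem:link} holds for all $w\ge2$.

To pass to monomials, fix a monomial $x^u$. Let $E$ be a set with $u_i$ elements labelled $x_i$, and let $x^S$ be the product of the labels in $S\subseteq E$. If a polymatroidal basis $C$ contains a divisor of $x^u$, the sets $S$ with $x^S\in C$ are the bases of a matroid $M_C$. If $C$ is representable, so is $M_C$: assign to each element labelled $x_i$ a generic vector of $V_i$, and apply Rado's theorem on independent transversals \cite[Chapter 41]{S}.

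\begin{proof}[Proof of Theorem \ref{thm:pair}]
Factorizations of $x^u$ lift to ordered partitions of $E$ into bases of $M_C$. Call a repartition of two of the parts a \emph{pair move}. We claim that pair moves connect all partitions. This is trivial for $d=2$. For $d\ge3$, induction shows that any one part of a partition determines its class under pair moves. By $(\ast_d)$ there is only one class.

Let $i,j,k$ be three positions. By Theorem \ref{thm:three}, a pair move in positions $i,j$ is a composition of exchanges and pair moves in positions $j,k$. Using this at most twice, we express every pair move by exchanges and pair moves in the two fixed positions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First, statement (1) holds for each factor $B_j$. For a basis with the SEP it follows from \cite[Theorem 5.3]{HH}, since two entries can be transposed by exchanges \cite[Lemma 3.1]{N}.

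Let $B_j=C^k$ with $C$ representable and $k\ge2$. Write each entry as a product of $k$ monomials from $C$. Apply Theorem \ref{thm:pair}, choosing both fixed positions within the first entry. A move within one entry does not change that entry. Every other move is an exchange in $C^k$.

Following \cite{N}, consider the $d\times s$ matrices with $j$-th column in $B_j$ and with product of all entries equal to $x^u$. Call two of them equivalent if they are connected by
\begin{itemize}
\item exchanges within a column, and
\item replacements of a row by a row with the same product.
\end{itemize}
We claim that all these matrices are equivalent. Passing to row products then gives (1), by Lemma \ref{lem:nonproper}. Passing to column products gives (2).

Write $B_j=C_j^{k_j}$, where either $C_j$ is representable and $k_j\ge2$, or $C_j$ has the SEP and $k_j=1$. By the first part of the proof, the class of a matrix depends only on its column products. It is therefore a function of the partitions $E=S_1\sqcup\dots\sqcup S_s$ in which $S_j$ is a base of $dk_jM_{C_j}$. These are the common bases of $\bigoplus_jdk_jM_{C_j}$ and a partition matroid on $E\times\{1,\dots,s\}$.

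Suppose this function is not constant. Lemma \ref{lem:cycle} gives inequivalent partitions $(S_j)$ and $(S'_j)$ such that each $S_j$ is matched with $S_j'$. It suffices to show, for each $j$, that $x^{S_j}$ and $x^{S'_j}$ have factorizations in $B_j$ that differ only in the first factor. The resulting matrices then differ by one row replacement, which is a contradiction.

If $k_j\ge2$, use Lemma \ref{lem:link}, and put the two exceptional parts into the first factor.

Suppose instead that $B_j$ has the SEP. Then $B_j$ and $B_j^d$ each consist of all monomials of a fixed degree whose exponents lie between fixed lower and upper bounds \cite[Theorem 2.3, Proposition 2.4]{N}. If two matched pairs $(e_1,e_1')$ and $(e_2,e_2')$ both changed the label, then $S_j-e_1+e_2'$ would be a base, which is impossible. So either $x^{S'_j}=x^{S_j}$, and we are done, or $x^{S'_j}=\frac{x_a}{x_c}x^{S_j}$ for some $a\ne c$.

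In the second case, take any factorization of $x^{S_j}$. Some factor $f$ is below the upper bound in $x_a$, and some factor $g$ is above the lower bound in $x_c$. If $f$ is at the lower bound in $x_c$, a symmetric exchange with $g$ raises $\deg_cf$ without raising $\deg_af$. So we may assume that $\frac{x_a}{x_c}f\in B_j$, and we take $f$ as the first factor.
\end{proof}

\section{Rees algebras and further questions}
Let $I$ be the ideal generated by a polymatroidal basis $B$. Give the variables $x_i$ degree $(1,0)$ and the variables $y_f$ degree $(0,1)$. The defining ideal of the Rees algebra of $I$ is generated by $\J_B$ and by elements of degree $(1,1)$; see \cite[Section 4]{N}. Theorem \ref{thm:main} therefore has the following consequence.

\begin{cor}
If $B$ is as in Theorem \ref{thm:main}, the Rees ideal of $I$ is generated by symmetric exchange relations and elements of degree $(1,1)$.
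\end{cor}

Theorem \ref{thm:three} is the only step whose proof needs linear algebra in an essential way. This suggests our first question.

\begin{que}
Does Conjecture \ref{conj} hold for the square of every polymatroidal basis?
\end{que}

Ercan \cite{E} showed that for Larson's matroid the conjecture fails only in degree two. Theorem \ref{thm:pair} confines the obstruction to one pair of factors, but it does not remove it.

\begin{que}
For a representable basis, do the symmetric exchange relations generate the toric ideal in all degrees at least three?
\end{que}

\end{document}
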